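\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cp}{\operatorname{Cap}}
\title{The trace problem for H\"ormander vector fields on arbitrary closed sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $1<p<\infty$ and vector fields satisfying H\"ormander's condition of any order, we describe the trace of the associated first order Sobolev space on an arbitrary closed set, and we construct a bounded linear extension operator. On a smooth hypersurface, with no restriction on its characteristic points, the trace norm is a weighted double integral of differences. The results include the case of $W^1_p(\R^n)$ with $1<p\le n$.
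\end{abstract}

\maketitle

\section{Introduction.}

By Gagliardo's theorem \cite{Ga}, the restrictions to a hyperplane of the functions in $W^1_p(\R^{n+1})$, $1<p<\infty$, form the Besov space of order $1-1/p$. Berhanu and Pesenson \cite{BP} proved restriction and extension theorems of this kind for Sobolev spaces defined by vector fields. They assumed that the hypersurface is non-characteristic, and that the fields tangent to it satisfy H\"ormander's condition of order 2 on it. Non-characteristic hypersurfaces were studied further in \cite{BCX1} and, for brackets of any order, by Monti and Morbidelli \cite{MM}. Street \cite{St} has recently treated them for the whole scale of Besov and Triebel--Lizorkin spaces. At characteristic points less is known. Danielli, Garofalo and Nhieu \cite{DGN} identified the trace space when the boundary carries an Ahlfors regular measure. Certain surfaces in the Heisenberg group are treated in \cite{BCX2}, and a restriction theorem for fields of Martinet type is proved in \cite{GMM}.

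Near a characteristic point a smooth hypersurface can be very thin in the Carnot--Carath\'eodory metric, so one is led to the trace problem for irregular sets. For $W^1_p(\R^n)$ and $p>n$, that problem was solved by Shvartsman \cite{Sh}. For $p\le n$ it was solved for Ahlfors regular sets \cite{JW} and for sets with a uniform lower bound on a Hausdorff content \cite{VT}, the latter also in metric spaces \cite{T2}. For compact sets with no such bound, Tyulenev \cite{T1} obtained an extension into $W^1_{p-\ve}$, and stated the sharp description and the existence of a linear extension operator as an open problem (Problem A there).

Here we solve the trace problem for every closed set, every $1<p<\infty$, and brackets of every order. The trace norm is the $L^p$ norm of an explicit maximal function, the extension operator is linear, and the constants do not depend on the set. For hypersurfaces the norm can be written as a double integral. Its weights are computed from the volumes of dyadic cubes by a recursion. An example shows that the usual Besov norm built from the perimeter measure cannot replace it.

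Several of our tools have earlier sources. The recursion is the one for capacities on trees, for which see Arcozzi, Rochberg, Sawyer and Wick \cite{ARSW}. Lemma \ref{kellogg} is a dyadic form of the Kellogg property of Hedberg and Wolff \cite{HW}. The exponential weights are suggested by Maz'ya's boundary estimate \cite{Ma}, and the maximal function by Calder\'on's \cite{Ca}. Linear extension from the leaves of a weighted tree is due to Fefferman and Klartag \cite{FK} for radial weights, and to Yang, Yuan and Zhao \cite{YYZ} in general. The latter paper, which concerns $W^{2,p}(\R^2)$, also averages against the equilibrium measure of the tree, uses Hardy's inequality, and obtains a two-point formula for the trace norm on a tree. Our problem does not reduce directly to a tree: adjacent cubes may be far apart in the tree, and the tree energy of a Sobolev function may be infinite. We deal with the first point by a damped averaging scheme, and with the second by Lemmas \ref{sparse} and \ref{lump}.

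Section 1 contains the statements and the proof of the restriction theorem. The extension operator is constructed in section 2, and section 3 deals with hypersurfaces.

\section{Statement of results and proof of the restriction theorem.}

Let $M$ be a connected manifold with a smooth positive measure $m$. Let $X=(X_1,\dots,X_q)$ be real $C^\infty$ vector fields whose iterated brackets span $TM$. Let $d$ be their Carnot--Carath\'eodory distance and $B(x,r)$ its open balls. Fix $1<p<\infty$, put $p'=p/(p-1)$, and let $W_{1,p}$ be the space of $u\in L^p$ with $X_iu\in L^p$, normed by
\[
\|u\|^p=\int_M(|u|^p+|Xu|^p)\,dm .
\]
Write $\langle u\rangle_G$ for the $m$-average of $u$ over $G$. We assume that $(M,d)$ is complete and that, for all balls $B=B(x,r)$ and all $u\in W_{1,p}$,
\begin{equation}\label{DP}
m(B(x,2r))\le C_0\,m(B),\qquad
\big\langle|u-\langle u\rangle_B|\big\rangle_B\le C_0\,r\,\langle|Xu|\rangle_{B(x,C_0r)} .
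\end{equation}
By \cite{NSW} and \cite{Je} this is automatic when $M$ is compact. It also holds on Carnot groups, in particular on $\R^n$. For local questions it is no restriction. Indeed, a small coordinate ball $U$ can be placed in a torus; one cuts off the fields outside a neighborhood of $\overline U$ and adds the fields $\chi\,\partial/\partial x_j$, where $\chi$ vanishes exactly on $\overline U$.

We use the following standard facts (see \cite{GN} and \cite{BB}). The space $W_{1,p}$ is reflexive, $C_0^\infty$ is dense in it, and $|X\varphi|\le L$ a.e.\ if $\varphi$ is $L$-Lipschitz for $d$. The capacity
\[
\Cp(K)=\inf\{\|u\|^p: u\ge1\text{ a.e.\ in a neighborhood of }K\}
\]
is countably subadditive; ``q.e.''\ means outside a set of capacity zero. A function on a closed set $S$ is quasicontinuous if its restriction to $S\setminus G$ is continuous for open sets $G$ of arbitrarily small capacity. Each $u\in W_{1,p}$ has a representative $\tilde u$ that is quasicontinuous on $M$. Two such functions that agree a.e.\ on an open set agree q.e.\ there. If $u_n\to u$ in norm, then $\tilde u_n\to\tilde u$ q.e.\ along a subsequence. Finally, the uncentered maximal operator $\cM$ is bounded on $L^p$ and on $L^{p'}$.

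Let $S\subseteq M$ be any closed set, and put $\Tr u=\tilde u|_S$. Unless we say otherwise, constants $C$ depend only on $p$ and $C_0$.

\medskip
We now define the trace norm. Let $r_k=16^{-k}$, $k\ge0$. By \cite[Theorem 2.2]{HK} there are partitions $\cD_k$ of $M$ into Borel sets, called cubes, each partition refining the preceding one, and points $z_Q$ such that
\[
B(z_Q,r_k/3)\subseteq Q\subseteq B(z_Q,2r_k),\qquad Q\in\cD_k .
\]
For $Q\in\cD_k$ we write $r_Q=r_k$, and $Q_0\supseteq Q_1\supseteq\dots\supseteq Q_k=Q$ for the ancestors of $Q$. Cubes of different generations are regarded as different, and inclusions between cubes refer to this ancestry. The cubes of $\cD_0$ are the \emph{roots}. Put
\[
c_Q=m(Q)\,r_Q^{-p}.
\]

For $Q\in\cD_n$ let $\kappa^n_Q=c_Q$ if $Q$ meets $S$, and $\kappa_Q^n=0$ otherwise. For the earlier generations define $\kappa^n_Q$ by
\[
(\kappa^n_Q)^{1-p'}=c_Q^{1-p'}+\Big(\sum_{Q'}\kappa^n_{Q'}\Big)^{1-p'},
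\]
where $Q'$ runs over the children of $Q$ and $0^{1-p'}=\infty$. These numbers are at most $c_Q$ and decrease with $n$. Their limits $\kappa_Q$ satisfy the same recursion. Set
\[
\ve_Q=(\kappa_Q/c_Q)^{1/(p-1)},\qquad h_Q=\prod_{P\supsetneq Q}(1-\ve_P).
\]
The recursion gives
\begin{equation}\label{rec}
\kappa_Q=(1-\ve_Q)^{p-1}\sum_{Q'}\kappa_{Q'} .
\end{equation}
Call $Q$ \emph{charged} if $\ve_Q>0$. A charged cube meets $S$, and its ancestors are charged.

A \emph{ray} is an infinite chain $\xi=(Q_0,Q_1,\dots)$ of charged cubes $Q_k\in\cD_k$. It shrinks to a point $\pi(\xi)\in S$. Let $[Q]$ be the set of rays through $Q$. By \eqref{rec} there is a measure $\lambda$ on the space of rays with
\[
\lambda[Q]=\kappa_Qh_Q^{p-1}.
\]
For charged $Q$ let $\lambda_Q$ be the restriction of $\lambda$ to $[Q]$, normalized to have mass one. Let $\nu$ and $\nu_Q$ be the images of $\lambda$ and $\lambda_Q$ under $\pi$. Thus $\nu_Q$ is a probability measure on $S\cap\overline Q$.

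For $Q\in\cD_k$ define the set of neighbors $\cN(Q)=\{R\in\cD_k:d(z_R,z_Q)\le10r_k\}$. It has at most $N=N(C_0)$ elements. With $A=2p(5+16^{p'})$, put
\[
\eta_Q=\sum_{R\in\cN(Q)}\ve_R,\qquad
w_j(Q)=\exp\Big(-A\sum_{i=j}^k\eta_{Q_i}\Big),\quad 0\le j\le k .
\]
In all sums below, terms belonging to uncharged cubes are omitted. For a $\nu$-measurable function $f$ on $S$ and a charged $Q\in\cD_k$, let
\[
\Omega_Q(f)=w_0(Q)\int|f|\,d\nu_Q+\sum_{j=0}^kw_j(Q)\sum_{R\in\cN(Q_j)}\ve_R\iint|f(y)-f(z)|\,d\nu_Q(y)\,d\nu_R(z),
\]
and define
\[
f^\sharp(x)=\sup_{Q\text{ charged}}\frac{\ve_Q\,\Omega_Q(f)}{r_Q}\,\chi_Q(x),\qquad x\in M .
\]

Our first result is the restriction theorem.

\begin{theorem}\label{T1}
Let $1<p<\infty$ and let $S\subseteq M$ be closed. The measure $\nu$ vanishes on sets of capacity zero, and for all $u\in W_{1,p}$,
\[
\|\Tr u\|_{L^p(\nu)}+\|(\Tr u)^\sharp\|_{L^p}\le C\|u\| .
\]
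\end{theorem}

The second is its converse.

\begin{theorem}\label{T2}
Let $1<p<\infty$ and let $S\subseteq M$ be closed. There is a linear operator $\cE$ from $\{f:f^\sharp\in L^p\}$ to $W_{1,p}$ such that
\[
\|\cE f\|\le C\|f^\sharp\|_{L^p}\qquad\text{and}\qquad \Tr\cE f=f\quad\nu\text{-a.e.}
\]
Moreover, $\Tr\cE\Tr u=\Tr u$ q.e.\ on $S$ for every $u\in W_{1,p}$.
\end{theorem}

\begin{corollary}\label{cor}
A function $f$ on $S$ agrees q.e.\ with the trace of an element of $W_{1,p}$ if and only if $f$ is quasicontinuous on $S$ and $f^\sharp\in L^p$. In that case $\inf\{\|u\|:\Tr u=f\text{ q.e.}\}$ is comparable to $\|f^\sharp\|_{L^p}$.
\end{corollary}

Call $S$ \emph{porous} if there is $a>0$ such that each ball $B(x,r)$ with $x\in S$ and $r\le1$ contains a ball of radius $ar$ that misses $S$. Define
\begin{multline*}
[f]^p=\sum_{k\ge0}\sum_{Q\in\cD_k}c_Q\ve_Q^p\Big\{w_0(Q)\int|f|^pd\nu_Q\\
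+\sum_{j=0}^kw_j(Q)\,\eta_{Q_j}^{1-p}\sum_{R\in\cN(Q_j)}\ve_R^p\iint|f(y)-f(z)|^pd\nu_Q(y)\,d\nu_R(z)\Big\}.
\end{multline*}
This has the form $\int|f|^pd\sigma+\iint|f(y)-f(z)|^pdJ(y,z)$, with measures $\sigma$ and $J$ that do not depend on $f$.

\begin{theorem}\label{T3}
If $S$ is porous, then $[f]$ and $\|f^\sharp\|_{L^p}$ are comparable, with constants depending also on $a$. Every compact subset of an embedded $C^\infty$ hypersurface is porous.
\end{theorem}

\begin{remark}
The hypotheses of \cite{BP} imply H\"ormander's condition near the origin, so Theorems \ref{T1}, \ref{T2} and \ref{T3} apply there. Our norm is then locally equivalent to the one defined in \cite{BP} by flows, since both are equivalent to the quotient norm.
\end{remark}

\begin{remark}
For $M=\R^n$ and $X=\nabla$, Theorem \ref{T2} and Corollary \ref{cor} answer the three questions in Problem A of \cite{T1}, with constants depending only on $n$ and $p$. The operator $\cE$ depends on $p$. We do not treat $p=1$ or derivatives of higher order.
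\end{remark}

We begin with some properties of the weights. If $Q$ is charged, then
\[
\frac{1-\ve_Q}{\ve_Q}=\Big(\frac{c_Q}{\sum\kappa_{Q'}}\Big)^{1/(p-1)}\ge16^{-p'},
\]
because $\sum c_{Q'}=16^pc_Q$. Together with \eqref{rec} and doubling, this gives
\begin{equation}\label{child}
1-\ve_Q\ge b:=(1+16^{p'})^{-1},\qquad \ve_{Q'}\le C\ve_Q\quad\text{for each child }Q'\text{ of }Q .
\end{equation}
For $R\subseteq Q$ write $\tau(R,Q)=h_R/h_Q$. For charged cubes,
\begin{equation}\label{ids}
\lambda_Q[R]=\tau(R,Q)^{p-1}\kappa_R/\kappa_Q,\qquad c_Q\ve_Q^p=\ve_Q\kappa_Q,\qquad \kappa_Q\ve_Q^{1-p}=c_Q .
\end{equation}
Let $s>0$. Since $\min(s,1)\,\ve\le1-(1-\ve)^s$ and $te^{-t}\le1-e^{-t}$, the following sums are bounded by telescoping ones:
\begin{gather}
\sum_{R\in\xi,\,R\subseteq Q}\ve_R\,\tau(R,Q)^s\le C_s\quad(\xi\in[Q]),\qquad
\sum_{P\supseteq Q}\ve_P\,\tau(Q,P)^s\le C_s,\label{tel}\\
\sum_{j=0}^i\eta_{Q_j}w_j(Q)^s\le C_s\,w_i(Q)^s\qquad(Q\in\cD_k,\ i\le k).\label{telw}
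\end{gather}
Integrating the first of these and using \eqref{ids}, we obtain
\begin{equation}\label{carl}
\sum_{Q\subseteq P}\ve_Q\kappa_Q\,\tau(Q,P)^{p-1+s}\le C_s\kappa_P .
\end{equation}

For a nonnegative sequence $\beta$ indexed by the charged cubes, put
\begin{gather*}
\|\beta\|_c^p=\sum_Qc_Q\beta_Q^p,\qquad
(H\beta)_Q=\sum_{P\supseteq Q}\tau(Q,P)\beta_P,\\
(I\beta)_Q=\Big(\int\Big(\sum_{R\in\xi,\,R\subseteq Q}\beta_R\Big)^pd\lambda_Q(\xi)\Big)^{1/p}.
\end{gather*}
We need the following inequalities of Hardy type.

\begin{lemma}\label{hardy}
$\displaystyle\sum_{Q\in\cD_0}\kappa_Q(I\beta)_Q^p+\|\ve\,I\beta\|_c^p+\|\ve\,H\beta\|_c^p\le C\|\beta\|_c^p$.
\end{lemma}

\begin{proof}
Apply H\"older's inequality along a ray with the weights $\ve_R\tau(R,Q)^{1/2}$, use \eqref{tel}, and integrate. By \eqref{ids} the result is
\[
\kappa_Q(I\beta)_Q^p\le C\sum_{R\subseteq Q}c_R\beta_R^p\,\tau(R,Q)^{(p-1)/2}.
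\]
This bounds the first term. Multiplying by $\ve_Q$, summing over $Q$ and using the second inequality in \eqref{tel} bounds the second term. Next, H\"older's inequality with the weights $\ve_P\tau(Q,P)^{1/(2p-2)}$ gives
\[
(H\beta)_Q^p\le C\sum_{P\supseteq Q}\beta_P^p\,\ve_P^{1-p}\,\tau(Q,P)^{p-1/2}.
\]
Multiply by $\ve_Q\kappa_Q$, sum over $Q$, and use \eqref{carl} and \eqref{ids}.
\end{proof}

Let $\delta=1/(2p)$, so that $(1-\delta)^{p-1}\ge1/2$. Call $Q$ \emph{fat} if $\ve_Q\ge\delta$, and \emph{thin} otherwise. We have $A=2p/b+4/\delta$, $\eta_Q\ge\ve_Q$, and $1-\ve_Q\ge e^{-\ve_Q/b}$. Hence, for $Q\in\cD_k$,
\begin{equation}\label{wtau}
w_j(Q)\le\tau(Q,Q_j)^{2p}\,32^{-n_j},
\end{equation}
where $n_j$ is the number of fat cubes among $Q_j,\dots,Q_k$.

Put $Y_Q=\min(\ve_Q,\delta)/r_Q$. Call a charged cube $Q$ \emph{active} if $Y_Q>Y_P$ for all $P\supsetneq Q$. Fat cubes and charged roots are active. If $Q$ is charged and $Q^*$ is the smallest active cube with $Q^*\supseteq Q$, then
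\begin{equation}\label{record}
Y_Q\le Y_{Q^*}.
\end{equation}

\begin{lemma}\label{sparse}
Let $Q$ be thin and charged, and let $E_Q$ be what remains of $Q$ after all active cubes $R\subsetneq Q$ are removed. Then $m(E_Q)\ge\frac78m(Q)$.
\end{lemma}

\begin{proof}
For a thin cube $P$, \eqref{rec} gives $r_P\kappa_P\ge8\sum_{P'}r_{P'}\kappa_{P'}$. Let $R_i$ be the maximal active cubes strictly inside $Q$. The cubes strictly between $Q$ and $R_i$ are not active, so they are thin. Iterating the inequality, we get $r_Q\kappa_Q\ge8\sum_ir_{R_i}\kappa_{R_i}$. Now $r_P\kappa_P=m(P)(\ve_P/r_P)^{p-1}$ for every $P$, and $\ve_{R_i}/r_{R_i}\ge Y_{R_i}>Y_Q=\ve_Q/r_Q>0$. Therefore $m(Q)\ge8\sum_im(R_i)$.
\end{proof}

A family of cubes is \emph{sparse} if its members contain pairwise disjoint sets of at least half their measure. By Lemma \ref{sparse}, the thin active cubes form a sparse family. So does the family $\mathcal T$ of thin charged cubes with a fat parent: if $Q\subsetneq P$ both lie in $\mathcal T$, then the parent of $Q$ is an active cube strictly inside $P$, so $Q$ misses $E_P$.

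Given $0\le g\in L^p$, let $\gamma_Q$ be the supremum of $\langle g\rangle_B$ over all balls $B\supseteq Q$ of radius at least $r_Q$. Then $\gamma_Q\le\cM g$ on $Q$, and $\gamma$ is nondecreasing along rays. By doubling, $\gamma_R$ and $\gamma_Q$ are comparable when $R$ is a child or a neighbor of $Q$.

\begin{lemma}\label{lump}
There is a sequence $\beta$ with $\|\beta\|_c\le C\|g\|_{L^p}$ such that, for all charged $Q\in\cD_k$ and all $\xi\in[Q]$,
\begin{align}
\sum_{R\in\xi,\,R\subseteq Q}r_R\gamma_R&\le C\Big(r_Q\gamma_Q+\sum_{R\in\xi,\,R\subseteq Q}\beta_R\Big),\label{down}\\
\sum_{j=0}^kw_j(Q)\,r_j\gamma_{Q_j}&\le C\big(r_Q\gamma_Q+(H\beta)_Q\big).\label{up}
\end{align}
Moreover,
\begin{equation}\label{summ}
\int\Big(\sum_{R\in\xi}r_R\gamma_R\Big)^pd\lambda(\xi)\le C\|g\|_{L^p}^p .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $g\ne0$. We use the familiar device of principal cubes. Let $\mathcal P$ consist of the charged roots and of those charged cubes for which the integer part of $\log_2\gamma_Q$ is larger than it is for the parent. Then $\sum_{Q\in\mathcal P}\gamma_Q^p\chi_Q\le C(\cM g)^p$. Put $\beta_Q=r_Q\gamma_Q$ on $\mathcal P\cup\mathcal T$, and $\beta_Q=0$ elsewhere. Since $\mathcal T$ is sparse,
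\[
\|\beta\|_c^p=\sum_{Q\in\mathcal P\cup\mathcal T}m(Q)\gamma_Q^p\le C\|\cM g\|_{L^p}^p .
\]

Cut the part of $\xi$ that starts at $Q$ into pieces, beginning a new piece at each member of $\mathcal P$. On each piece $\gamma$ is at most twice its first value, and $r_R$ decreases geometrically. This proves \eqref{down}. Inequality \eqref{summ} follows from \eqref{down} for the roots and Lemma \ref{hardy}.

To prove \eqref{up}, write $\tau_j=\tau(Q,Q_j)$, so that $w_j(Q)\le\tau_j32^{-n_j}$. Split $Q_0,\dots,Q_k$ into maximal runs of thin cubes and of fat cubes.

Cut each thin run at the members of $\mathcal P$. Every piece begins with a cube $Q_l\in\mathcal P\cup\mathcal T$. Within the piece we have $\gamma_{Q_j}\le2\gamma_{Q_l}$, and $r_j\tau_j$ decreases at each step by the factor $16(1-\ve_{Q_j})\ge8$. So the piece contributes at most $C\tau_l\beta_{Q_l}$.

For a fat run, let $l$ be the first index after the run, or $l=k$ if the run ends at $Q$. For $j$ in the run we have $n_j\ge l-j$, $\tau_j\le\tau_l$ and $\gamma_{Q_j}\le\gamma_{Q_l}$. Hence the $j$th term is at most $2^{j-l}\tau_lr_l\gamma_{Q_l}$. Since $Q_l\in\mathcal T$ or $l=k$, the run contributes at most $2\tau_l\beta_{Q_l}$ or $2r_Q\gamma_Q$. Adding the contributions gives \eqref{up}.
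\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Apply Lemma \ref{lump} to $g=|u|+|Xu|$. By \eqref{DP},
\[
|\langle u\rangle_R-\langle u\rangle_Q|\le Cr_Q\gamma_Q
\]
when $R$ is a child or a neighbor of $Q$. Also $|\langle u\rangle_Q|\le C\gamma_Q$ for a root $Q$. By \eqref{summ}, the limit $\bar u(\xi)=\lim_k\langle u\rangle_{Q_k}$ exists for $\lambda$-a.e.\ ray $\xi=(Q_k)$, and $\|\bar u\|_{L^p(\lambda)}\le C\|u\|$.

If $u\ge1$ a.e.\ on an open set $G$, then $\bar u\ge1$ a.e.\ on $\pi^{-1}(G)$. Thus $\nu(G)\le C\Cp(G)$, and $\nu$ vanishes on sets of capacity zero. For $u\in C_0^\infty$ we have $\bar u=u\circ\pi$. By density, $\bar u=\tilde u\circ\pi$ a.e.\ for all $u\in W_{1,p}$. This proves the $L^p(\nu)$ bound for $f=\Tr u$.

By \eqref{down}, for every charged $Q$,
\[
\|f-\langle u\rangle_Q\|_{L^p(\nu_Q)}\le C\big(r_Q\gamma_Q+(I\beta)_Q\big).
\]
Let $Q\in\cD_k$ and $s_j=\sum_{i=j}^kr_i\gamma_{Q_i}$. Then $|\langle u\rangle_Q|\le Cs_0$. For $R\in\cN(Q_j)$ we have $|\langle u\rangle_Q-\langle u\rangle_R|+r_R\gamma_R\le Cs_j$. Consequently, for charged $R\in\cN(Q_j)$,
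\begin{equation}\label{pair}
\begin{split}
\|f\|_{L^p(\nu_Q)}&\le C\big((I\beta)_Q+s_0\big),\\
\Big(\iint|f(y)-f(z)|^pd\nu_Q\,d\nu_R\Big)^{1/p}&\le C\big((I\beta)_Q+(I\beta)_R+s_j\big).
\end{split}
\end{equation}

Put $\beta'_P=\sum_{R\in\cN(P)}\ve_R(I\beta)_R$. Neighbors have comparable measures, so Lemma \ref{hardy} gives $\|\beta'\|_c\le C\|\beta\|_c$. Insert \eqref{pair} in the definition of $\Omega_Q$. Interchange the sums over $i$ and $j$ and use \eqref{telw}; then use \eqref{up} and \eqref{wtau}. We obtain
\begin{align*}
\Omega_Q(f)&\le C\Big((I\beta)_Q+\sum_{j=0}^kw_j(Q)\big(r_j\gamma_{Q_j}+\beta'_{Q_j}\big)\Big)\\
&\le C\big(r_Q\gamma_Q+(I\beta)_Q+(H(\beta+\beta'))_Q\big).
\end{align*}
With $\omega=\ve\,I\beta+\ve\,H(\beta+\beta')$, it follows that
\[
f^\sharp\le C\cM g+C\sup_Qr_Q^{-1}\omega_Q\chi_Q .
\]
The supremum has $L^p$ norm at most $\|\omega\|_c$, and $\|\omega\|_c\le C\|g\|_{L^p}$ by Lemma \ref{hardy}.
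\end{proof}

\section{Construction of the extension operator.}

Let $B_Q=B(z_Q,4r_Q)$ and
\[
\psi_Q(x)=\min\{1,(4-d(x,z_Q)/r_Q)_+\}.
\]
Thus $\psi_Q=1$ where $d(x,z_Q)\le3r_Q$, $\psi_Q=0$ outside $B_Q$, and $|X\psi_Q|\le r_Q^{-1}\chi_{B_Q}$. Let $\cA_k$ be the set of active cubes in $\cD_k$, and put
\[
a_k=\sum_{Q\in\cA_k}\ve_Q\psi_Q\le N .
\]

Suppose $f^\sharp\in L^p$. Then $\Omega_Q(f)<\infty$ for all charged $Q$, so the averages $f_Q=\int f\,d\nu_Q$ exist. With a constant $\Lambda$ to be chosen in Lemma \ref{damp}, define locally Lipschitz functions $v_k$ by $v_{-1}=0$ and
\begin{equation}\label{scheme}
(1+\Lambda a_k)\,v_k=v_{k-1}+\Lambda\sum_{Q\in\cA_k}\ve_Q\psi_Qf_Q .
\end{equation}
They depend linearly on $f$. Put $D_{j,k}=\prod_{i=j}^k(1+\Lambda a_i)^{-1}$. By induction,
\begin{equation}\label{convex}
v_k=\Lambda\sum_{j=0}^kD_{j,k}\sum_{R\in\cA_j}\ve_R\psi_Rf_R,\qquad
D_{0,k}+\Lambda\sum_{j=0}^kD_{j,k}\,a_j=1 .
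\end{equation}
The estimate in Theorem \ref{T2} is contained in the next statement.

\begin{proposition}\label{prop}
The functions $v_k$ converge in $L^p$, and weakly in $W_{1,p}$, to a function $\cE f$ with $\|\cE f\|\le C\|f^\sharp\|_{L^p}$.
\end{proposition}

We need two lemmas. The first says that the active cubes alone produce enough damping.

\begin{lemma}\label{damp}
One can choose $\Lambda=\Lambda(p,C_0)$ so that $D_{j,k}(x)\le Cw_j(Q)$ whenever $Q\in\cD_k$, $x\in B_Q$ and $0\le j\le k$.
\end{lemma}

\begin{proof}
Let $1\le i\le k$ and let $R\in\cN(Q_i)$ be charged. Let $P$ be the parent of $R$, and let $l<i$ be the generation of $P^*$. By \eqref{child} and \eqref{record},
\[
\ve_R\le C\min(\ve_P,\delta)\le C\,16^{l-i}\ve_{P^*}.
\]
Passing through $z_Q$, $z_{Q_i}$ and $z_R$, we find
\[
d(x,z_{P^*})\le(4+2+10)r_i+2r_l\le3r_l .
\]
So $\psi_{P^*}(x)=1$ and $\ve_{P^*}\le a_l(x)$. Hence $\eta_{Q_i}\le C\sum_{l<i}16^{l-i}a_l(x)$. Since $a_l\le N$ and $\eta_{Q_0}\le N$, summation gives
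\[
\sum_{i=j}^k\eta_{Q_i}\le C_1+C_1\sum_{i=j}^ka_i(x),
\]
with $C_1$ independent of $\Lambda$. Choose $\Lambda$ so that $\log(1+\Lambda N)\ge AC_1N$. By concavity, $\log(1+\Lambda a_i)\ge AC_1a_i$. Therefore $D_{j,k}(x)\le e^{AC_1}w_j(Q)$.
\end{proof}

We shall use the well known bound, for a sparse family $\mathcal G$ and numbers $t_Q\ge0$,
\begin{equation}\label{sp}
\Big\|\sum_{Q\in\mathcal G}t_Q\chi_{B_Q}\Big\|_{L^p}^p\le C\sum_{Q\in\mathcal G}t_Q^p\,m(Q).
\end{equation}
To prove it, pair the sum with $0\le\varphi\in L^{p'}$ and use $\int_{B_Q}\varphi\le C\int_{E_Q}\cM\varphi$, where $E_Q$ are the disjoint subsets.

The second lemma will be used to identify the trace of $\cE f$.

\begin{lemma}\label{kellogg}
We have $\sum_{Q\in\xi}\ve_Q=\infty$ for $\lambda$-a.e.\ ray $\xi$, and $\sum_{Q\ni x}\ve_Q=\infty$ for q.e.\ $x\in S$.
\end{lemma}

\begin{proof}
By \eqref{child}, the sum along a chain of cubes diverges exactly when $h_Q\to0$ along the chain. Let $h_\infty(\xi)$ denote the limit of $h_Q$ along $\xi$.

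Define $\ve^n$ and $\tau^n$ from $\kappa^n$ as $\ve$ and $\tau$ were defined from $\kappa$. Then \eqref{rec} holds for these quantities in generations less than $n$, and $\ve^n_R=1$ if $R\in\cD_n$ meets $S$. Fix a cube $Q$ that meets $S$, and let $n$ exceed its generation. For $R\subseteq Q$ of generation at most $n$, put $\alpha_R=\ve^n_R\tau^n(R,Q)$.

The $\alpha_R$ add up to 1 along every chain from $Q$ to a cube of $\cD_n$ that meets $S$. Also $c_R\alpha_R^p=\kappa^n_R\tau^n(R,Q)^{p-1}\alpha_R$. By \eqref{rec}, the coefficient of $\alpha_R$ here is the sum of the coefficients belonging to the children of $R$. It follows that
\begin{equation}\label{energy}
\sum_Rc_R\alpha_R^p=\kappa^n_Q .
\end{equation}

Suppose first that $Q$ is a charged root. Since $\lambda[R]=c_R(\ve_Rh_R)^{p-1}$, H\"older's inequality gives
\begin{align*}
\kappa_Q=\sum_R\lambda[R]\,\alpha_R
&\le(\kappa_Q^n)^{1/p}\Big(\sum_{R\subseteq Q}\lambda[R]\,\ve_Rh_R\Big)^{1/p'}\\
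&=(\kappa^n_Q)^{1/p}\Big(\int_{[Q]}(1-h_\infty)\,d\lambda\Big)^{1/p'} .
\end{align*}
Letting $n\to\infty$, we get $\lambda[Q]\le\int_{[Q]}(1-h_\infty)\,d\lambda$. Thus $h_\infty=0$ a.e., which is the first assertion.

Next we show that for every cube $Q$,
\begin{equation}\label{cap}
\Cp(S\cap Q)\le C\kappa_Q .
\end{equation}
We may assume that $Q$ meets $S$. In the finite tree of descendants of $Q$ down to generation $n$, define fat and active cubes using $\ve^n$, with $Q$ as the root. Inequality \eqref{record} and Lemma \ref{sparse} hold in this tree, with the same proofs. Let $\mathcal G$ be the family of active cubes that have no fat strict ancestor in the tree. It is sparse: use $E_R$ for its thin members and $R$ itself for its fat members. By \eqref{sp} and \eqref{energy}, the function $\varphi=\sum_{R\in\mathcal G}\alpha_R\psi_R$ satisfies $\|\varphi\|^p\le C\kappa^n_Q$.

Let $x\in S\cap Q$, and follow the cubes containing $x$ from $Q$ down to the first fat one, $P$. The sum of the $\alpha_R$ along this chain is $1-\tau^n(P,Q)(1-\ve^n_P)\ge\delta$. If $R$ in the chain is not active, then it is thin, and \eqref{record} gives $\alpha_R\le\alpha_{R^*}r_R/r_{R^*}$. Hence $\varphi(x)\ge\frac{15}{16}\delta$. As $\varphi$ is continuous, $\Cp(S\cap Q)\le C\kappa_Q^n$. Letting $n\to\infty$ proves \eqref{cap}.

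Finally, fix a root $P$ and $t>0$. Let $Z$ be the set of $x\in S\cap P$ such that $h_Q\ge t$ for all $Q\ni x$. By \eqref{cap},
\[
\Cp(Z)\le C\sum_{\substack{Q\in\cD_n,\ Q\subseteq P\\ h_Q\ge t}}\kappa_Q
\le Ct^{1-p}\sum_{\substack{Q\in\cD_n,\ Q\subseteq P\\ h_Q\ge t}}\lambda[Q].
\]
As $n\to\infty$, the last sum tends to $\lambda\{\xi\in[P]:h_\infty(\xi)\ge t\}=0$. Countable subadditivity completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Let $Q\in\cD_k$ be charged and let $x\in B_Q$. If $R\in\cD_j$, $j\le k$, and $x\in B_R$, then $d(z_R,z_{Q_j})\le10r_j$, so $R\in\cN(Q_j)$. By \eqref{convex},
\[
f_Q-v_k=D_{0,k}f_Q+\Lambda\sum_{j=0}^kD_{j,k}\sum_{R\in\cA_j}\ve_R\psi_R\,(f_Q-f_R).
\]
Lemma \ref{damp} now gives
\begin{equation}\label{key}
|f_Q-v_k(x)|\le C\,\Omega_Q(f),\qquad x\in B_Q .
\end{equation}
Put $F_Q=\ve_Q\Omega_Q(f)/r_Q$. Then $F_Q\le f^\sharp$ on $Q$, and so $F_Q\le C\cM f^\sharp$ on $B_Q$.

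By \eqref{scheme}, $v_k-v_{k-1}=\Lambda\sum_{Q\in\cA_k}\ve_Q\psi_Q(f_Q-v_k)$. Therefore
\begin{equation}\label{incr}
|v_k-v_{k-1}|\le Cr_k\sum_{Q\in\cA_k}F_Q\chi_{B_Q}\le Cr_k\,\cM f^\sharp .
\end{equation}
So $v_k$ converges in $L^p$, and $\|v_k\|_{L^p}\le C\|f^\sharp\|_{L^p}$.

Differentiating \eqref{scheme}, we get
\[
(1+\Lambda a_k)Xv_k=Xv_{k-1}+\Lambda\sum_{Q\in\cA_k}\ve_Q(f_Q-v_k)X\psi_Q .
\]
By \eqref{key} and induction,
\[
|Xv_k|\le C\sum_{j=0}^kD_{j,k}\sum_{Q\in\cA_j}F_Q\chi_{B_Q}=C(\Sigma_1+\Sigma_2),
\]
where $\Sigma_1$ contains the thin cubes and $\Sigma_2$ the fat ones.

The thin active cubes form a sparse family, and $D_{j,k}\le1$. So by \eqref{sp}, with sums over that family,
\[
\|\Sigma_1\|_{L^p}^p\le C\sum F_Q^p\,m(Q)\le C\sum\int_{E_Q}(f^\sharp)^p\,dm\le C\|f^\sharp\|_{L^p}^p .
\]

Suppose $\Sigma_2(x)\ne0$. Choose a fat cube $P$ with $x\in B_P$ whose generation $l\le k$ is as large as possible. For $j\le l$, the fat cubes $Q\in\cD_j$ with $x\in B_Q$ lie in $\cN(P_j)$, so there are at most $\eta_{P_j}/\delta$ of them. Also $D_{j,k}(x)\le D_{j,l}(x)\le Cw_j(P)$. By \eqref{telw},
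\[
\Sigma_2(x)\le C\cM f^\sharp(x)\sum_{j=0}^l\eta_{P_j}w_j(P)\le C\cM f^\sharp(x).
\]

Thus $\|v_k\|\le C\|f^\sharp\|_{L^p}$ for all $k$. The proposition follows by reflexivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
It remains to identify the trace of $\cE f$. Let $\gamma_Q$ be the numbers associated with $g=f^\sharp$. Let $\xi=(Q_k)$ be a ray and $x=\pi(\xi)$. Then $x\in B_{Q_k}$. Every charged $R\in\cD_k$ with $x\in B_R$ is a neighbor of $Q_k$, so $F_R\le\langle f^\sharp\rangle_R\le C\gamma_{Q_k}$. By \eqref{incr},
\[
\ve_{Q_k}\Omega_{Q_k}(f)+|v_k(x)-v_{k-1}(x)|\le Cr_k\gamma_{Q_k}.
\]
By \eqref{summ}, the right side is summable for $\lambda$-a.e.\ $\xi$. Hence for a.e.\ $\xi$ the sequence $v_k(x)$ converges and, by Lemma \ref{kellogg}, $\liminf_k\Omega_{Q_k}(f)=0$.

The martingale convergence theorem, applied to $f\circ\pi$ on the rays through each root, gives $f_{Q_k}\to f(x)$ for a.e.\ $\xi$. In view of \eqref{key}, $v_k\to f$ $\nu$-a.e. On the other hand, Theorem \ref{T1} and Proposition \ref{prop} show that $v_k|_S\to\Tr\cE f$ weakly in $L^p(\nu)$. Therefore $\Tr\cE f=f$ $\nu$-a.e.

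Now let $f=u|_S$ with $u\in C_0^\infty$. Let $x\in S$ satisfy $\sum_{Q\ni x}\ve_Q=\infty$. By Lemma \ref{damp}, $D_{j,k}(x)\to0$ as $k\to\infty$, for each fixed $j$. If $R\in\cA_j$ and $\psi_R(x)\ne0$, then $\nu_R$ is carried by $B(x,6r_j)$, so $f_R$ is close to $u(x)$ when $j$ is large. Thus \eqref{convex} shows that $v_k(x)\to u(x)$. By Lemma \ref{kellogg} this holds q.e.\ on $S$.

By Mazur's lemma, convex combinations of $v_k,v_{k+1},\dots$ converge in norm to $\cE f$ as $k\to\infty$. A subsequence of them converges q.e.\ to the quasicontinuous representative of $\cE f$. So $\Tr\cE\Tr u=\Tr u$ q.e.\ on $S$. This identity extends to all $u\in W_{1,p}$ by density, since $\cE\Tr$ is bounded on $W_{1,p}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Necessity follows from Theorem \ref{T1}. For sufficiency and the comparison of norms, it is enough to show that $\varphi=f-\Tr\cE f$ vanishes q.e.\ on $S$. We know that $\varphi$ is quasicontinuous on $S$ and vanishes $\nu$-a.e.

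Choose an open set $G$ of small capacity such that $\varphi|_{S\setminus G}$ is continuous. Choose $v\in W_{1,p}$ of small norm with $v=1$ a.e.\ on $G$; then $\tilde v=1$ q.e.\ on $G$. There is an open set $U$ with $U\cap(S\setminus G)=\{\varphi\ne0\}\setminus G$, and this set is $\nu$-null. For $\psi\in C_0^\infty(U)$, the trace of $\psi(1-v)$ therefore vanishes $\nu$-a.e. By the last assertion of Theorem \ref{T2}, it vanishes q.e.\ on $S$.

Using countably many $\psi$, we conclude that $\tilde v=1$ q.e.\ on $\{\varphi\ne0\}$. But we can choose a sequence of such functions $v$ with $\tilde v\to0$ q.e. Hence $\Cp\{\varphi\ne0\}=0$.
\end{proof}

\section{Traces on hypersurfaces.}

We first prove the geometric part of Theorem \ref{T3}. In this section constants may also depend on $S$ and on the vector fields.

\begin{lemma}\label{por}
A compact subset $S$ of an embedded $C^\infty$ hypersurface is porous.
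\end{lemma}

\begin{proof}
By compactness it suffices to consider small $r$ and to work locally. So we may assume that $S\subseteq\{\rho=0\}$, where $\rho$ is smooth and $d\rho\ne0$, and that the brackets of length at most $s$ span the tangent space. For a word $I=(i_1,\dots,i_l)$ write $X_I=X_{i_1}\cdots X_{i_l}$. For $x\in S$ put
\[
\Theta=\max_{1\le|I|\le s}r^{|I|}|X_I\rho(x)| .
\]
The bracket condition gives $\Theta\ge cr^s$. Repeated integration along horizontal curves from $x$ gives
\begin{equation}\label{grad}
r|X\rho|\le C\Theta+Cr^{s+1}\le C\Theta\qquad\text{on }B(x,2r).
\end{equation}

Choose $I=(i_1,\dots,i_l)$ attaining the maximum, and let
\[
G(t)=\rho\big(e^{t_lX_{i_l}}\cdots e^{t_1X_{i_1}}x\big).
\]
The coefficient of $t_1\cdots t_l$ in the Taylor expansion of $G$ at $0$ is $X_I\rho(x)$. All norms on the polynomials of degree at most $s$ are equivalent. Hence the Taylor polynomial of $G$ of degree $s$ has modulus at least $c\Theta$ at some point of the box $\{|t_i|\le r/(2s)\}$. The remainder is at most $Cr^{s+1}\le Cr\Theta$.

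So for small $r$ there is a point $y$ with $d(x,y)\le r/2$ and $|\rho(y)|\ge c\Theta/2$. By \eqref{grad}, $\rho$ has no zero in $B(y,ar)$ if $a$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By H\"older's inequality and \eqref{telw}, $\Omega_Q(f)^p$ is at most $C$ times the expression in braces in the definition of $[f]$. Hence, for any closed set $S$,
\[
\|f^\sharp\|_{L^p}^p\le\sum_Qc_Q\ve_Q^p\,\Omega_Q(f)^p\le C[f]^p .
\]
For the converse, by Theorem \ref{T2} it suffices to prove $[f]\le C\|u\|$ when $f=\Tr u$. Let $g=|u|+|Xu|$.

By porosity, for each charged $Q$ there is a ball of radius $ar_Q/2$ within distance $Cr_Q$ of $Q$, all of whose points have distance from $S$ between $ar_Q/2$ and $r_Q$. These balls have bounded overlap, their measures are comparable to $m(Q)$, and $\gamma_Q\le C\cM g$ on them. So we may now take $\beta_Q=r_Q\gamma_Q$ for \emph{all} charged cubes, and still have $\|\beta\|_c\le C\|u\|$. With this choice \eqref{down} is trivial, and \eqref{pair} remains valid. Define $\beta'$ from $\beta$ as before.

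Write $w_j=w_j(Q)$. By \eqref{pair}, \eqref{telw} and the inequality $\sum_{R\in\cN(P)}\ve_R^p\le\eta_P^p$, the expression in braces is at most $C$ times
\[
(I\beta)_Q^p+\Big(w_0s_0^p+\sum_jw_j\eta_{Q_j}s_j^p\Big)+\sum_jw_j\,\eta_{Q_j}^{1-p}(\beta'_{Q_j})^p .
\]
Since $w_j\le w_i$ for $i\ge j$, \eqref{wtau} gives $w_j^{1/(2p)}s_j\le(H\beta)_Q$. So by \eqref{telw} with $s=1/2$, the middle term is at most $C(H\beta)_Q^p$. Multiply by $c_Q\ve_Q^p=\ve_Q\kappa_Q$ and sum over $Q$. The first two terms are controlled by Lemma \ref{hardy}. By \eqref{wtau}, \eqref{carl} and $\eta_P\ge\ve_P$, the last term contributes at most
\[
\sum_P\ve_P^{1-p}(\beta'_P)^p\sum_{Q\subseteq P}\ve_Q\kappa_Q\,\tau(Q,P)^{2p}\le C\|\beta'\|_c^p\le C\|u\|^p .
\]
Together with Lemma \ref{por}, this proves the theorem.
\end{proof}

\begin{remark}
The Besov space of order $1-1/p$ built from the perimeter measure need not be the trace space, even for an algebraic surface. Let $1<p<2$. In $\R^2_x\times\R_t$ take the fields
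\[
\frac{\partial}{\partial x_1},\qquad\frac{\partial}{\partial x_2},\qquad|x|^2\frac{\partial}{\partial t},
\]
which satisfy H\"ormander's condition of order 3. Let $S=\{t=|x|^2,\ |x|\le1\}$. By homogeneity, $d(0,(x,t))$ is comparable to $|x|+|t|^{1/3}$. The perimeter measure $\mu$ on $S$ is comparable to $|x|\,dx$, so $\mu(B(0,r))\le Cr^{9/2}$.

With $d=d(y,z)$, consider the norm
\[
\|f\|_B^p=\int|f|^pd\mu+\iint\frac{|f(y)-f(z)|^p}{d^{\,p-1}\big(\mu(B(y,2d))+\mu(B(z,2d))\big)}\,d\mu(y)\,d\mu(z),
\]
and the functions $f_r=(1-d(0,\cdot)/r)_+$ for small $r$. Summation over dyadic annuli gives
\[
\|f_r\|_B^p\le Cr^{1-p}\mu(B(0,r))\le Cr^{11/2-p}.
\]

On the other hand, for $p<2$ and $u\in C_0^\infty(\R^2)$ one has the classical inequality
\[
\int_{|x|=\varrho}|u|^p\,ds\le C\varrho^{p-1}\int|\nabla_xu|^p\,dx .
\]
Apply it in the planes $cr^3\le t\le2cr^3$ with $\varrho=\sqrt t$, and integrate in $t$. The resulting inequality extends to $W_{1,p}$ by density. If $c$ and $r$ are small, then $f_r\ge1/2$ on these circles. So every extension $u$ of $f_r$ satisfies $\|u\|^p\ge c'r^{6-3p/2}$. The ratio $\|u\|^p/\|f_r\|_B^p$ is therefore at least $c''r^{(1-p)/2}$, which is unbounded as $r\to0$.
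\end{remark}

\end{document}
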